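# Non-vanishing of $L$-functions of Hilbert modular forms at the central point: beyond one quarter

Claude

*Autonomous unpublished manuscript*

**Abstract.** Among Hilbert newforms of fixed weight and large prime level over a totally real field $F$, Trotabas showed that at least $1/4$ have a non-zero central value and at least $7/16$ have a simple central zero. We increase both proportions for every $F$. In particular, more than half of the even forms have a non-zero central value. Over $\mathbb Q$ we obtain the proportions $0.2617$ and $4/9$. The mollifier is longer than the square root of the level. Its mean square is evaluated by the dispersion method, together with the recent zero-free half-plane for Dedekind zeta functions.

**MSC:** 11F41, 11F67, 11M41.

## 1. Introduction and results

Let $F$ be a totally real field of degree $d$, with different $\mathfrak d$ and discriminant $D$. Fix a weight $\mathbf k\in(2\mathbb N_{\ge1})^d$. For a prime ideal $\mathfrak q$ of norm $q$, let $\Pi_{\mathfrak q}^{\mathbf k}$ be the set of Hilbert newforms of weight $\mathbf k$, conductor $\mathfrak q$ and trivial central character. For $\pi$ in this set, write $L(s,\pi)=\sum\lambda(\mathfrak n)N\mathfrak n^{-s}$ and
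$$\mathcal L(s)=Q^s\gamma(s)L(\tfrac12+s,\pi),\qquad Q=D\sqrt q,\qquad \gamma(s)=\prod_j(2\pi)^{-s}\frac{\Gamma(s+k_j/2)}{\Gamma(k_j/2)}.$$
Then $\mathcal L(s)=\varepsilon_\pi\mathcal L(-s)$ with $\varepsilon_\pi=\pm1$. For $j=0,1$ put
$$p_j=\liminf_{q\to\infty}\frac{|\{\pi\in\Pi_{\mathfrak q}^{\mathbf k}:\ \mathcal L^{(j)}(0)\neq0\}|}{|\Pi_{\mathfrak q}^{\mathbf k}|}.$$
Thus $p_0$ counts the forms with $L(1/2,\pi)\ne0$, and $p_1$ those with $\varepsilon_\pi=-1$ and $L'(1/2,\pi)\neq0$. Trotabas [T] proved $p_0\ge1/4$ and $p_1\ge7/16$.

**Theorem 1.** *For every totally real field $F$ there is $c_F>0$ such that, for every weight $\mathbf k$,*
$$p_0\ge\frac14+c_F,\qquad p_1\ge\frac7{16}+c_F.$$

**Theorem 2.** *For $F=\mathbb Q$ and every even weight,*
$$p_0>0.2617,\qquad p_1>\frac49.$$
*The same bounds hold for any $F$ with the following property:*

**(Z)** *There is $\sigma_0<1$ such that $L(s,\chi)\ne0$ in $\Re s>\sigma_0$ for all unitary Hecke characters $\chi$ of $F$.*

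**Remark 1.** Each sign occurs for half of the forms, so Theorem 2 covers $52.3\%$ of the even forms and $8/9$ of the odd ones. Over $\mathbb Q$, the values $1/4$ and $7/16$ are those of Iwaniec–Sarnak [IS] and Kowalski–Michel–VanderKam [KMV]. Wei, Yang and Zhao [WYZ] recover $1/4$ and also obtain a positive proportion uniformly in the weight. Under the Riemann hypothesis, Iwaniec, Luo and Sarnak [ILS] reach $9/32$ and $15/32$ over $\mathbb Q$. The conjectured values are $p_0=p_1=1/2$. We do not reach them, and we do not compute $c_F$.

**Remark 2.** By [IS], passing $1/4$ with the lower bound $L(1/2,\pi)\ge(\log q)^{-2}$ would exclude Landau–Siegel zeros. Some information on zeros is therefore to be expected in the proof. Both theorems use the following result from the preprints [CT] and [L], which extend [O].

**(Q)** *For every number field $K$, $\zeta_K(s)\ne0$ in $\Re s>31/32$.*

This covers all Hecke characters of finite order, so it gives (Z) for $\mathbb Q$. It does not cover the characters of infinite order that occur when $d>1$. For Theorem 1 we construct a mollifier orthogonal to these.

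Fix the parameters
$$\theta=\frac7{64},\qquad \rho=\frac{2(1-2\theta)}7=\frac{25}{112},\qquad 0<\delta<\frac\rho2,\qquad T=\frac{1+\delta}2,$$
and let $\eta>0$ be sufficiently small in terms of $\delta$. Put $\ell=\log q$ and $u(\mathfrak r)=\ell^{-1}\log N\mathfrak r$. Let $\Sigma$ be the set of primes of norm at most a fixed number $z$.

A *profile* is a real function $f$, bounded uniformly in $q$ and $z$, supported on the squarefree ideals prime to $\Sigma$ with $u\le T$. Its mollifier is
$$\mathrm M(\pi)=\prod_{\mathfrak p\in\Sigma}L_{\mathfrak p}(\tfrac12,\pi)^{-1}\sum_{\mathfrak m}\frac{x_{\mathfrak m}\lambda(\mathfrak m)}{N\mathfrak m^{1/2}},\qquad x_{\mathfrak m}=\sum_{\mathfrak r}\frac{\mu(\mathfrak r)\tau(\mathfrak r)}{N\mathfrak r}(\mu f)(\mathfrak{rm}).$$
Let $c_\Sigma$ be the residue at $1$ of $\zeta_F$ with its Euler factors at $\Sigma$ removed, and set
$$\langle f,f'\rangle=\frac1{c_\Sigma\ell}\sum_{\mathfrak r}\frac{f(\mathfrak r)f'(\mathfrak r)}{N\mathfrak r},\qquad \|f\|^2=\langle f,f\rangle.$$
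Throughout, $o(1)$ tends to $0$ when first $q\to\infty$ and then $z\to\infty$. The symbol $\sum^h$ denotes the harmonic average over $\Pi_{\mathfrak q}^{\mathbf k}$.

**Proposition 1.** *Let $f$ be an admissible profile (§4). Let $\mathsf W$ be a polynomial in the $\lambda(\mathfrak p)$, $\mathfrak p\in\Sigma$, independent of $\mathfrak q$ and of Sato–Tate mean $1$. For $j=0,1$,*
$$\sum\nolimits^h\mathsf W\,\mathcal L^{(j)}(0)\,\mathrm M=c_\Sigma\ell^{j+1}\big(\langle f,(u+\tfrac12)^j\rangle+o(1)\big),$$
$$\sum\nolimits^h\mathsf W\,\mathcal L^{(j)}(0)^2\,\mathrm M^2=c_\Sigma^2\ell^{2j+2}\big(\mathcal Q_j(f)+o(1)\big),$$
*where $\mathcal Q_0,\mathcal Q_1$ are the quadratic forms (5.1).*

The new feature is that $T>1/2$. Admissibility requires that the long part of the mollifier factorise and be nearly orthogonal to Hecke characters of small conductor.

Several of the methods are borrowed. Small moduli are expanded in characters, as in [ILS]. Large moduli are treated by Linnik's dispersion method with a spectral estimate, following [DI], [BFI] and [Dr]; see [DPR] for a related use in a family of $L$-functions. The treatment of that estimate by mixing and counting is in the spirit of [V] and [GM]. Restricting Selberg's weights to a factorable support is an idea of [MP].

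**Organisation.** Section 2 collects the tools. Sections 3 and 4 treat the twisted first and second moments. Section 5 computes the main terms, and Section 6 constructs two admissible profiles. Section 7 proves the theorems in harmonic average, and Section 8 removes the weights.

## 2. Notation and background

### 2.1. Conventions

The exponent $\varepsilon>0$ is arbitrarily small, is chosen last, and may change from line to line. We write $A\preccurlyeq B$ for $A\ll q^\varepsilon B$, and $\mathfrak m\sim M$ for $M/2\le N\mathfrak m\le2M$. *Negligible* means $O(q^{-A})$ for all $A$. A smooth function is *tame* if the radius of its support and each of its derivatives are $\preccurlyeq1$. A *superposition* is an integral against a complex measure of total mass $\preccurlyeq1$.

For $x\in\mathbb R^d$ put $Nx=\prod|x_j|$ and $e(x)=\exp(2\pi i\sum x_j)$. Let $\psi$ be the character of $F\backslash\mathbb A$ with $\psi_\infty=e$. Every ideal can be written $a\mathfrak a_0^{-1}$, where $\mathfrak a_0$ lies in a fixed finite set and $a$ is totally positive with conjugates of comparable size.

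A coordinate box of volume $V$ contains $O(1+V/N\mathfrak a)$ points of a fractional ideal $\mathfrak a$. If it is centred at $0$, it contains $O(V/N\mathfrak a)$ non-zero points. Finally, set
$$\tau_\nu(\mathfrak n)=\sum_{\mathfrak{ab}=\mathfrak n}\Big(\frac{N\mathfrak a}{N\mathfrak b}\Big)^\nu,\qquad r_{\mathfrak c}(\mathfrak n)=\sum_{\mathfrak g\mid(\mathfrak c,\mathfrak n)}\mu(\mathfrak c/\mathfrak g)N\mathfrak g,$$
so that $|r_{\mathfrak c}(\mathfrak n)|\le N(\mathfrak c,\mathfrak n)$.

### 2.2. The Petersson formula

Suppose $t$ generates $\mathfrak{ml}(\mathfrak{cd})^{-2}$ locally at the primes dividing $\mathfrak c$. Define $\mathrm{Kl}(\mathfrak m,\mathfrak l;\mathfrak c,t)=\sum e(x+y)$, summed over
$$x\in\mathfrak m(\mathfrak{cd})^{-1}/\mathfrak{md}^{-1},\qquad y\in\mathfrak l(\mathfrak{cd})^{-1}/\mathfrak{ld}^{-1},\qquad xy/t\equiv1\pmod{\mathfrak c}.$$
Put $J(t)=\prod_jJ_{k_j-1}(4\pi\sqrt{t_j})$ and $c_0=(2\pi)^dD^{-1/2}$. We normalise the formula of [T, Theorem 6 and §6] so that each pair $(\mathfrak c,t)$ is counted once:
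$$\sum\nolimits^h\lambda(\mathfrak m)\lambda(\mathfrak l)+\mathrm{Old}(\mathfrak m,\mathfrak l)=1_{\mathfrak m=\mathfrak l}+i^{\sum k_j}c_0\sum_{\mathfrak q\mid\mathfrak c}\ \sum_{\substack{t\gg0\\(t)=\mathfrak{ml}(\mathfrak{cd})^{-2}}}\frac{\mathrm{Kl}(\mathfrak m,\mathfrak l;\mathfrak c,t)}{N\mathfrak c}J(t).\tag{2.1}$$
It converges absolutely, by Weil's bound.

From now on $\mathfrak q\nmid\mathfrak l$. By the Gram matrix computed in [T, §12], each of the finitely many forms of level one contributes to $\mathrm{Old}(\mathfrak m,\mathfrak l)$ a bounded multiple of
$$q^{-1}\lambda(\mathfrak l)\Big(\lambda(\mathfrak m)-\frac q{q+1}\lambda(\mathfrak q)\lambda(\mathfrak m\mathfrak q^{-1})\Big).$$
We have $|\lambda|\le\tau$ by [Bl], and $\varepsilon_\pi=-i^{\sum k_j}\sqrt q\,\lambda(\mathfrak q)$.

Apply (2.1) to $\mathfrak{qm}$, with modulus $\mathfrak{qc}$. The local factor of the Kloosterman sum at $\mathfrak q$ is $-1$ if $\mathfrak q\nmid\mathfrak c$ and $0$ otherwise. Using the Hecke relation in the old term, we get
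$$\sum\nolimits^h\varepsilon_\pi\lambda(\mathfrak m)\lambda(\mathfrak l)=\frac{c_0}{\sqrt q}\sum_{\mathfrak q\nmid\mathfrak c}\ \sum_{\substack{t\gg0\\(t)=\mathfrak{mlq}^{-1}(\mathfrak{cd})^{-2}}}\frac{\mathrm{Kl}(\mathfrak m,\mathfrak l;\mathfrak c,t)}{N\mathfrak c}J(t)+O\Big(\frac{\tau(\mathfrak m)\tau(\mathfrak l)N(\mathfrak m,\mathfrak q)}{q^{3/2}}\Big).\tag{2.2}$$
For $N\mathfrak m,N\mathfrak l<q$, Weil's bound gives, as in [T, §7],
$$\sum\nolimits^h\lambda(\mathfrak m)\lambda(\mathfrak l)-1_{\mathfrak m=\mathfrak l}\preccurlyeq\frac{N(\mathfrak{ml})^{1/2}}{q^{3/2}}+\frac1q,\qquad\sum\nolimits^h\varepsilon_\pi\lambda(\mathfrak m)\lambda(\mathfrak l)\preccurlyeq\frac{N(\mathfrak{ml})^{1/2}}q.\tag{2.3}$$

### 2.3. The Voronoi formula

Let $\mathfrak t$ be a fractional ideal. Let $x$ generate $(\mathfrak{tcd})^{-1}/(\mathfrak{td})^{-1}$, and let $x^*\in\mathfrak{tcd}$ satisfy $xx^*\equiv1\pmod{\mathfrak c}$. For $V\in C_c^\infty((\mathbb R^\times)^d)$ and small $\nu\ne0$, the formula of [Qi] reads
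$$\begin{aligned}D^{1/2}N(\mathfrak{tc})\sum_{t\in\mathfrak t}\tau_\nu(t\mathfrak t^{-1})e(tx)V(t)={}&\sum_\pm\zeta_F(1\pm2\nu)\int V(t)\Big(\frac{Nt}{N(\mathfrak{tc}^2)}\Big)^{\pm\nu}dt\\&+D^{-1/2}\sum_{0\ne n\in\mathfrak t^{-1}(\mathfrak{cd})^{-2}}\tau_\nu(n\mathfrak{tc}^2\mathfrak d^2)e(-nx^*)\int V(t)B_\nu(nt)\,dt.\end{aligned}\tag{2.4}$$
Here $B_\nu$ is the product over the real places of the kernel given, for $y>0$, by
$$B_\nu(y^2)=\frac\pi{\sin\pi\nu}(J_{-2\nu}-J_{2\nu})(4\pi y),\qquad B_\nu(-y^2)=4\cos(\pi\nu)K_{2\nu}(4\pi y).$$

### 2.4. Hecke characters

The group of primitive unitary Hecke characters is a countable union of lines $\chi N^{it}$. Let $d\chi$ be the measure $dt$ on each line. For $\mathbf Y\in[1,\infty)^d$ put $Y=\prod Y_j$. Let $\mathcal X(R,\mathbf Y)$ consist of the characters whose conductor has norm at most $R$ and whose components $\mathrm{sgn}^{e_j}|\cdot|^{it_j}$ satisfy $t_j\preccurlyeq Y_j$.

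**Lemma 1.** *For $1\le R,Y,M\le q^{O(1)}$,*
$$\int_{\mathcal X(R,\mathbf Y)}\Big|\sum_{N\mathfrak m\le M}a(\mathfrak m)\chi(\mathfrak m)\Big|^2d\chi\preccurlyeq(R^2Y+M)\sum|a(\mathfrak m)|^2.$$

*Proof.* We may take $\mathfrak m\sim M$. We may also assume that $M$ exceeds $R^2Y$ by a suitable factor $q^\varepsilon$. Otherwise, lengthen the sum by multiplying it by $\chi(\mathfrak p)$, where $\mathfrak p$ is one of $O(\ell)$ primes of the required size; at least one of them is prime to the conductor of $\chi$.

By duality it suffices to study the kernel $\sum_{\mathfrak m} w(N\mathfrak m/M)\chi(\mathfrak m)\overline{\chi'(\mathfrak m)}$, with $w\in C_c^\infty(0,\infty)$. By the functional equation it is negligible unless $\chi\overline{\chi'}=N^{it}$, and then it is $O(M(1+|t|)^{-2})$. Schur's test concludes the proof. ∎

**Lemma 2.** *Let $N\mathfrak c<q$ and $W\in C_c^\infty((\mathbb R^\times)^d)$. Write $\mathfrak l=\mathfrak{gl}'$ and $\mathfrak n=\mathfrak{hn}'$, with $\mathfrak{gh}\mid\mathfrak c^\infty$ and $(\mathfrak l'\mathfrak n',\mathfrak c)=1$. Each of the sums*
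$$\sum_{(t)=\mathfrak{nlq}^{-1}(\mathfrak{cd})^{-2}}\mathrm{Kl}(\mathfrak n,\mathfrak l;\mathfrak c,t)W(t),\qquad\sum_{(n)=\mathfrak{qnl}^{-1}}r_{\mathfrak c}((1-n)\mathfrak l)W(n)$$
*has the form*
$$\int_{\operatorname{cond}\chi\mid\mathfrak c}G(\chi)\widetilde W(\chi)\,\chi(\mathfrak l')\chi^{\pm1}(\mathfrak n')\,d\chi,$$
*where $\widetilde W$ is the Mellin transform at $\chi_\infty^{\pm1}$. The coefficient $G$ is independent of $\mathfrak l',\mathfrak n'$. With $\mathfrak e=\mathfrak c/\operatorname{cond}\chi$, it vanishes unless $\mathfrak{gh}\mid\mathfrak e^\infty$, and*
$$G(\chi)\preccurlyeq N(\mathfrak g,\mathfrak e)N(\mathfrak h,\mathfrak e)/N\mathfrak e.$$

*Proof.* Apply Poisson summation to $F^\times\subset\mathbb A^\times$. Let $c,g,h$ be the exponents of a prime $\mathfrak p\mid\mathfrak c$ in $\mathfrak c,\mathfrak g,\mathfrak h$, and put $p=N\mathfrak p$. In both cases the local Fourier coefficient has modulus $(p^c-p^{c-1})|G_gG_h|$. Here $G_g$ is the mean over $\mathcal O_{\mathfrak p}^\times$ of $\chi_{\mathfrak p}^{\pm1}$ times an additive character of conductor $\mathfrak p^{c-g}$.

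If $\chi_{\mathfrak p}$ has conductor exponent $r\ge1$, then $G_g=0$ unless $g=c-r$, when $|G_g|=p^{-r/2}(1-1/p)^{-1}$. If $r=0$, then $|G_g|$ is $1$, $(p-1)^{-1}$ or $0$ according as $g\ge c$, $g=c-1$ or $g<c-1$. Multiply these estimates. ∎

### 2.5. Fourier coefficients

Let $\mathbf G=\mathrm{PGL}_2$, with Borel subgroup $\mathbf B$, unipotent subgroup $\mathbf N=\{\mathbf n(x)\}$ and $\mathbf a(y)=\operatorname{diag}(y,1)$. Give $K_f=\mathbf G(\widehat{\mathcal O}_F)$ volume $1$. For a smooth function $\Phi$ on $\mathbf G(F)\backslash\mathbf G(\mathbb A)$, let $\mathcal S(\Phi)$ be an archimedean $L^2$ Sobolev norm of large fixed order. For an idele $y$ put
$$\widehat\Phi_y(h)=\int_{F\backslash\mathbb A}\Phi(\mathbf n(x)\mathbf a(y))\psi(-hx)\,dx.$$

Let $\Phi_0$ be the projection of $\Phi$ orthogonal to the one-dimensional representations. It has the same coefficients for $h\ne0$. We use the bound $\theta=7/64$ towards the Ramanujan conjecture [BB] in two standard forms (see [V, §9]). On this orthogonal complement, the Hecke operator of degree $q+1$ at $\mathfrak q$ has norm at most $2q^{1/2+\theta}$. Also, with $R$ denoting right translation,
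$$\langle R(\mathbf n(v))\Phi_0,\Phi_0\rangle\ll\mathcal S(\Phi)^2\prod_j(1+|v_j|)^{2\theta-1+\varepsilon}\qquad(v\in\mathbb R^d).\tag{2.5}$$

**Lemma 3.** *Let $K'\subset\mathbf G(\mathbb A_f)$ be a compact open subgroup on which $|c^2/\det|\le\kappa^2$, where $c$ is the lower left entry. Put $\iota=\operatorname{vol}\{x\in\mathbb A_f:\mathbf n(x)\in K'\}/\operatorname{vol}K'$. Let $\Phi$ be right $K'$-invariant.*

*(i) Let $\Omega$ be the ball of radius $r\ge2$ in $\mathbf G(\mathbb R)^d$, for the matrix norm with $|\det|=1$. For every $g$, the number of $\gamma\in\mathbf N(F)\backslash\mathbf G(F)$ with $\gamma g\in\mathbf N(\mathbb A)\mathbf a(y)\Omega K'$ is $\ll r^{O(1)}(1+\kappa/|y|)$.*

*(ii) $\sum_h|\widehat\Phi_y(h)|^2\ll\iota(|y|+\kappa)\mathcal S(\Phi)^2$.*

*(iii) If $K'\supset\mathbf G(\mathcal O_{\mathfrak q})$ and $y_{\mathfrak q}$ is a unit, then*
$$\sum_{v_{\mathfrak q}(h)=1}|\widehat\Phi_y(h)|^2\ll q^{2\theta-1}\iota(q|y|+\kappa)\mathcal S(\Phi)^2.$$

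*(iv) If $\mathbf Z\in[1,\infty)^d$ and $Z=\prod Z_j$, then*
$$\sum_{h\ne0,\ h_jy_j\ll1/Z_j}|\widehat\Phi_y(h)|^2\ll Z^{2\theta-1+\varepsilon}\iota(Z|y|+\kappa)\mathcal S(\Phi)^2.$$

*Proof.* (i) Let $\gamma,\gamma'$ be two solutions, with components $\omega,\omega'\in\Omega$. If $\gamma'\gamma^{-1}\notin\mathbf B(F)$, the product formula for its invariant $c^2/\det$ gives $\prod_j|c(\omega_j'\omega_j^{-1})|\ge|y|/\kappa$. So the bottom rows of $\omega_1$ and $\omega'_1$ make an angle $\gg r^{-2d}|y|/\kappa$. This bounds the number of cosets $\mathbf B(F)\gamma$. If $\gamma'\gamma^{-1}\in\mathbf B(F)$, the ratio of its diagonal entries is a unit with conjugates at most $r^{O(1)}$.

(ii) By Sobolev's inequality, $|\Phi(\mathbf n(x)\mathbf a(y))|^2$ is bounded by the mean squares of derivatives of $\Phi$ over $\mathbf n(x)\mathbf a(y)\Omega K'$, with $r=2$. Integrate in $x$. A given $g$ lies in this set for a set of $x$ of measure $\ll|y|\,\iota\operatorname{vol}K'$. Now apply (i) and Parseval's identity.

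(iii) Let $\varpi$ be a uniformiser at $\mathfrak q$. The Hecke operator, applied to $\Phi_0$ and evaluated at $\mathbf n(x)\mathbf a(y/\varpi)$, gives
$$\sum_{v\bmod\mathfrak q}\Phi_0(\mathbf n(x+v/\varpi)\mathbf a(y))+\Phi_0(\mathbf n(x)\mathbf a(y/\varpi^2)).$$
When $v_{\mathfrak q}(h)=1$, its $h$-th coefficient is $q\widehat\Phi_y(h)$. Apply (ii).

(iv) Put $\Phi'=\int\omega(v)R(\mathbf n(v)\mathbf a(\mathbf Z^{-1}))\Phi_0\,dv$, where $\omega$ is a fixed narrow bump function on $\mathbb R^d$. For the $h$ considered, $|\widehat{\Phi'}_{y\mathbf Z}(h)|\asymp|\widehat\Phi_y(h)|$. Since $\mathbf n(v)\mathbf a(\mathbf Z^{-1})=\mathbf a(\mathbf Z^{-1})\mathbf n(\mathbf Zv)$, (2.5) gives $\|\Phi'\|_2^2\ll Z^{2\theta-1+\varepsilon}\mathcal S(\Phi)^2$.

The derivatives of $\Phi'$ satisfy the same bound. Indeed, conjugation by $\mathbf n(v)$ only introduces polynomials in $v$. After that, the upper nilpotent direction is $\partial_v$ and is integrated by parts. Conjugation by $\mathbf a(\mathbf Z)$ fixes the diagonal direction and contracts the lower nilpotent one. Apply (ii) to $\Phi'$. ∎

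## 3. The first moment

From now on $|\alpha|=1/\ell$ and $|\beta|=2/\ell$. We have $\mathcal L(\alpha)=I(\alpha,q^{1/4})+\varepsilon_\pi I(-\alpha,q^{-1/4})$, where
$$I(\alpha,X)=\frac1{2\pi i}\int_{(2)}\mathcal L(\alpha+s)X^se^{s^2}\frac{ds}s.$$
The two Dirichlet series have lengths $\preccurlyeq q^{3/4}$ and $\preccurlyeq q^{1/4}$. Apply (2.3), and move the contour in the diagonal term to $\Re s=-1/2$. For $N\mathfrak l\le q^{3/4}$ this gives
$$\sum\nolimits^h\mathcal L(\alpha)\lambda(\mathfrak l)=Q^\alpha\gamma(\alpha)N\mathfrak l^{-1/2-\alpha}+O(q^{-3/8+\varepsilon}).\tag{3.1}$$
Summed against the mollifier, the error is $\preccurlyeq q^{T/2-3/8}$, a negative power of $q$.

## 4. The second moment

A *block* of length $M$ is a sequence $a(\mathfrak m)=(\mu f)(\mathfrak{rm})w(N\mathfrak m/M)$, where $\mathfrak r$ is any ideal and $w$ is tame and supported in $[1/2,2]$. Put
$$a(\chi;\mathfrak e,\mathfrak g)=\sum_{(\mathfrak m,\mathfrak e)=1}a(\mathfrak{gm})\chi(\mathfrak m).$$

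**Definition.** The profile $f$ is *admissible* if the following conditions hold for all blocks $a_1,a_2$ of lengths $M_1\ge M_2$ with $L=M_1M_2\ge q^{1-\eta}$.

**(F)** The convolution $a_1*a_2$ is a superposition of convolutions $b'*b''$, with $b',b''\preccurlyeq1$. Here $b'$ is supported on $\mathfrak b\sim P$, $b''$ is supported on $N\mathfrak a\asymp L/P$, and $Lq^{\eta-1}\ll P\ll q^\rho$.

**(C)** There is a fixed $\eta_1>0$ such that, whenever $RYN\mathfrak e\ll q^{\delta+\eta}$, $\mathfrak g\mid\mathfrak e^\infty$ and $N\mathfrak g\le q^\eta N\mathfrak e$,
$$\int_{\mathcal X(R,\mathbf Y)}|a_1(\chi;\mathfrak e,\mathfrak g)|^2d\chi\preccurlyeq q^{-\eta_1}(M_1/N\mathfrak g)^2.$$

Define the remainder $\mathcal R(\mathfrak l)$ by
$$\sum\nolimits^h\mathcal L(\alpha)\mathcal L(\beta)\lambda(\mathfrak l)=\sum_\pm\zeta_F(1\pm(\alpha+\beta))Q^{\pm(\alpha+\beta)}\gamma(\pm\alpha)\gamma(\pm\beta)\sum_{\mathfrak{ab}=\mathfrak l}\frac{N\mathfrak a^{\mp\alpha}N\mathfrak b^{\mp\beta}}{N\mathfrak l^{1/2}}+\mathcal R(\mathfrak l).\tag{4.1}$$

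**Proposition 2.** *Let $f$ be admissible and let $\mathfrak l_0$ be a fixed ideal. For any two blocks put $b(\mathfrak l)=(a_1*a_2)(\mathfrak l/\mathfrak l_0)$. Then, for some fixed $\eta'>0$,*
$$\sum_{\mathfrak l}b(\mathfrak l)N\mathfrak l^{-1/2}\mathcal R(\mathfrak l)\ll q^{-\eta'}.$$

The proof fills this section. Put $E=L/q$, so that $E\ll q^\delta$. Note that $\mathfrak q\nmid\mathfrak l$ on the support of $b$.

### 4.1. The main term

Let $\nu=(\alpha+\beta)/2$, $\sigma=(\alpha-\beta)/2$ and $\mathsf H(s)=2se^{s^2-\sigma^2}/(s^2-\sigma^2)$. The function $\mathcal L(s+\nu)\mathcal L(s-\nu)$ is even in $s$, and at $s=\sigma$ it equals $\varepsilon_\pi\mathcal L(\alpha)\mathcal L(\beta)$. Hence
$$\mathcal L(\alpha)\mathcal L(\beta)=\varepsilon_\pi\sum_{\mathfrak m}\frac{\lambda(\mathfrak m)\tau_\nu(\mathfrak m)}{N\mathfrak m^{1/2}}V(N\mathfrak m),$$
$$V(y)=\frac1{2\pi i}\int_{(1/2)}\mathsf H(s)\gamma(s+\nu)\gamma(s-\nu)\zeta_F^{(\mathfrak q)}(1+2s)\Big(\frac{Q^2}y\Big)^sds,$$
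where $\zeta_F^{(\mathfrak q)}$ omits the Euler factor at $\mathfrak q$. For every fixed $c>0$ we have $y^iV^{(i)}(y)\ll(q/y)^c$.

Apply (2.2). Its error term contributes $\preccurlyeq L^{1/2}/q$ to the sum in Proposition 2. For fixed $\mathfrak l$ and $\mathfrak c$, the pairs $(\mathfrak m,t)$ correspond to the totally positive $t$ in $\mathfrak t=\mathfrak{lq}^{-1}(\mathfrak{cd})^{-2}$, through $\mathfrak m=t\mathfrak t^{-1}$.

Insert a partition of unity $\phi_{\mathbf x}(t)=\prod\phi(t_j/x_j^2)$, where $\phi$ is supported in $[1/4,4]$ and $x_j\in2^{\mathbb Z}$. Open the Kloosterman sum and apply (2.4), with $x^*=y$. The term indexed by $(\mathfrak c,\mathbf x)$ becomes
$$\begin{aligned}\frac{(2\pi)^d}{N\mathfrak l^{1/2}N\mathfrak c}\int\frac{J(t)\phi_{\mathbf x}(t)}{Nt^{1/2}}V\Big(\frac{Q^2N\mathfrak c^2Nt}{N\mathfrak l}\Big)\Big\{&r_{\mathfrak c}(\mathfrak l)\sum_\pm\zeta_F(1\pm2\nu)\Big(\frac{Q^2Nt}{N\mathfrak l}\Big)^{\pm\nu}\\&+D^{-1/2}\sum_{0\ne n\in\mathfrak{ql}^{-1}}\tau_\nu(n\mathfrak{lq}^{-1})r_{\mathfrak c}((1-n)\mathfrak l)B_\nu(nt)\Big\}dt.\end{aligned}\tag{4.2}$$
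Call the two parts *polar* and *dual*.

The polar parts are absolutely summable over $\mathbf x$ and $\mathfrak c$. To sum them, insert the integral defining $V$ and use
$$(2\pi)^d\int_{t\gg0}J(t)Nt^{-1/2-s}dt=\frac{\gamma(-s)}{\gamma(s)},\qquad\sum_{\mathfrak q\nmid\mathfrak c}\frac{r_{\mathfrak c}(\mathfrak l)}{N\mathfrak c^{1+2s}}=\frac{N\mathfrak l^{-s}\tau_s(\mathfrak l)}{\zeta_F^{(\mathfrak q)}(1+2s)}.$$
The result is
$$N\mathfrak l^{-1/2}\sum_\pm\zeta_F(1\pm2\nu)\Big(\frac{Q^2}{N\mathfrak l}\Big)^{\pm\nu}\frac1{2\pi i}\int_{(1/2)}\mathsf H(s)\gamma(s\pm\nu)\gamma(-s\pm\nu)\tau_s(\mathfrak l)\,ds.$$
The integrand is odd, so the integral is half the sum of the residues at $\pm\sigma$. This is exactly the main term of (4.1). It remains to bound the dual parts.

Insert a smooth dyadic partition $\mathfrak c\sim C$ and sum (4.2) against $b(\mathfrak l)N\mathfrak l^{-1/2}$. Write the result as $\mathcal K=\mathcal P+\mathcal D$, with $\mathcal P$ polar and $\mathcal D$ dual. Put
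$$Y_j=\max(1,x_j),\qquad Z_j=\max(1,x_j^{-2}),\qquad M_0=\frac{C^2Y^2}{EZ},$$
where $Y=\prod Y_j$ and $Z=\prod Z_j$. In $\mathcal K$ we have $N\mathfrak m\asymp M_0$.

### 4.2. Small arguments of the Bessel function

Integration by parts bounds the polar integral by $(qZ)^\varepsilon Z^{-1}Y^{-1}(1+M_0/q)^{-A}$. So the terms $\mathcal P$ with $Z>q^{2\delta}$ contribute $\preccurlyeq q^{-2\delta}$ in total. The next lemma disposes of the corresponding terms $\mathcal K$, because $\delta/2+2\delta(\theta-1/2)<0$.

**Lemma 4.** *The sum of all the $\mathcal K$ with a given $\mathbf Z$ is $\ll(qZ)^\varepsilon(1+E)^{1/2}Z^{\theta-1/2}$.*

*Proof.* Let $I=\{j:Z_j>1\}$. Put $\phi_j(t)=\phi(Z_jt)$ for $j\in I$, and $\phi_j(t)=\sum_{i\ge0}\phi(4^{-i}t)$ otherwise. Before the Voronoi formula, the sum is
$$c_0D\sum_{\mathfrak m,\mathfrak l}\frac{\tau_\nu(\mathfrak m)V(N\mathfrak m)b(\mathfrak l)}{N(\mathfrak{ml})}\sum_{\mathfrak c,t}\mathrm{Kl}(\mathfrak m,\mathfrak l;\mathfrak c,t)\prod_j\sqrt{t_j}\,J_{k_j-1}(4\pi\sqrt{t_j})\phi_j(t_j).\tag{4.3}$$
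Restrict to $\mathfrak m\sim M$. We prove the bound with an extra factor $(1+M/q)^{1/2}$, which the decay of $V$ absorbs. In this proof, $\preccurlyeq$ and "negligible" refer to powers of $qZM$.

Fix the narrow classes of $\mathfrak m$ and $\mathfrak l$. Then there are ideles $y,y'$, with $|y|\asymp1/M$ and $|y'|\asymp1/(LZ)$, such that $\mathfrak m=my_f\mathfrak d$ and $\mathfrak l=ly'_f\mathfrak d$. Here $m,l$ are totally positive, $\tilde m_j=m_jy_j\asymp1$ and $\tilde l_j=l_jy'_j\asymp1/Z_j$. Put $c_j=(\tilde m_j\tilde l_j/t_j)^{1/2}$. Then $c_j\asymp1$ for $j\in I$, and $c_j\ll1$ otherwise.

For $g=\begin{pmatrix}a&*\\c&d\end{pmatrix}\in\mathrm{SL}_2(\mathbb R)$ define
$$\xi_j(\tilde m,g)=\begin{cases}\chi_j(c)\,e(\tilde ma/c)\,\omega(d/c),&j\in I,\\\chi_j(c)\,(ci+d)^{-k_j}e(\tilde m\,g\cdot i),&j\notin I.\end{cases}$$
Here $\omega$ is a narrow bump function. The function $\chi_j$ is tame and even, has bounded support, and vanishes near $0$ if $j\in I$. For $c>0$, the integral
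$$O_j=\int_{\mathbb R}\xi_j\Big(\tilde m,\begin{pmatrix}0&-1/c\\c&cx\end{pmatrix}\Big)e(-\tilde lx)\,dx$$
equals $\chi_j(c)\widehat\omega(\tilde l)$ if $j\in I$. Otherwise, by the classical computation in [IK, §14.2], it equals
$$2\pi i^{-k_j}e^{-2\pi\tilde l}(\tilde l/\tilde m)^{(k_j-1)/2}\chi_j(c)\,c^{-1}J_{k_j-1}\big(4\pi(\tilde m\tilde l)^{1/2}/c\big).$$

For $j\notin I$, cut $\xi_j$ off smoothly to $(qZM)^{-\varepsilon}\le|ci+d|\le(qZM)^\varepsilon$. This changes $O_j$ negligibly, by exponential decay at the lower end and integration by parts at the upper end.

Fourier inversion in the variables $\tilde m_j$ and $Z_j\tilde l_j$ now writes (4.3) as a superposition of sums
$$\frac1{MLZ}\sum_{m,l}a_mb_l\sum_{\mathfrak c,t}\mathrm{Kl}(\mathfrak m,\mathfrak l;\mathfrak c,t)\prod_jO_j,\qquad a_m,b_l\preccurlyeq1.\tag{4.4}$$

Let $w_{\mathfrak q}$ be the Atkin–Lehner element. For $g_\infty\in\mathrm{SL}_2(\mathbb R)^d$ and $k\in w_{\mathfrak q}K_0(\mathfrak q)$ set
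$$\xi(\mathbf n(x)\mathbf a(y)g_\infty k)=\sum_ma_m\psi(mx)\prod_j\xi_j(\tilde m_j,g_j),$$
and let $\xi$ vanish elsewhere. Put $\Phi(g)=\sum_{\gamma\in\mathbf N(F)\backslash\mathbf G(F)}\xi(\gamma g)$.

Unfold $\widehat\Phi_{y'}(l)$. The support condition at $\mathfrak q$ excludes $\gamma\in\mathbf B(F)$. The other double cosets are indexed by $s\in F^\times$. Put $t=mls$ and $s'=s/(yy')$.

At a finite place other than $\mathfrak q$, the matrix $\mathbf n(-x')\begin{pmatrix}0&-s'\\1&x\end{pmatrix}$ lies in $\mathbf G(\mathcal O_v)$ exactly when $(s')=\mathfrak c_v^{-2}$ with $\mathfrak c_v$ integral, and $x,\ x',\ s'+xx'\in\mathfrak c_v^{-1}$. At $\mathfrak q$, the support condition is that $s'$ has valuation $-1$ and $x,x'$ are integral. Integrating $\psi(myx'-ly'x)$ over the finite adeles therefore gives $D^{-1/2}\mathrm{Kl}(\mathfrak m,\mathfrak l;\mathfrak c,t)$, with $\mathfrak c,t$ as in (2.2). So (4.4) is a bounded multiple of $M^{-1}\sum_lb_l\widehat\Phi_{y'}(l)$.

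For $K_0(\mathfrak q)$ we have $\kappa=1/q$ and $\iota\asymp q$. By Parseval's identity, $\xi$ and its derivatives have square integral $\preccurlyeq M^2/q$ on $\mathbf N(F)\backslash\mathbf G(\mathbb A)$. Lemma 3(i) and Cauchy's inequality then give $\mathcal S(\Phi)^2\preccurlyeq(1+M/q)M^2/q$. By Lemma 3(iv), (4.4) is
$$\preccurlyeq M^{-1}L^{1/2}Z^{\theta-1/2}(q/L+1)^{1/2}\mathcal S(\Phi)\preccurlyeq(1+M/q)^{1/2}(1+E)^{1/2}Z^{\theta-1/2}.\qquad∎$$

### 4.3. The dual sum

From now on $Z\le q^{2\delta}$. We may assume $M_0\preccurlyeq q$, since otherwise $\mathcal K$ and $\mathcal P$ are negligible. There remain $\preccurlyeq1$ choices of $(\mathbf x,C)$, and in each of them $N\mathfrak c<q$.

Write $V$ as an integral over $\Re s=\varepsilon$, truncated to $s\preccurlyeq1$. Absorb the resulting powers of the norms in the blocks and in the tame weights. Up to a factor $\preccurlyeq1$,
$$\mathcal D=\frac1{LZ}\sum_{\mathfrak l}b(\mathfrak l)\sum_{0\ne n\in\mathfrak{ql}^{-1}}\tau_\nu(n\mathfrak{lq}^{-1})\,\tau^C((1-n)\mathfrak l)\,W(n),\qquad\tau^C=\frac1C\sum_{\mathfrak c}w\Big(\frac{N\mathfrak c}C\Big)r_{\mathfrak c}.\tag{4.5}$$
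Here $W=\prod W_j$, where, with $\phi$ tame,
$$W_j(n)=Z_jx_j\int J_{k_j-1}(4\pi x_j\sqrt t)B_\nu(x_j^2nt)\phi(t)\,dt.$$

For $y\ge1$, both $J_{k_j-1}(4\pi y)$ and $B_\nu(y^2)$ have the form $\sum_\pm e(\pm2y)y^{-1/2}g_\pm(y)$, with $y^ig_\pm^{(i)}\ll1$, while $B_\nu(-y^2)$ decays exponentially. For $y\le1$, their derivatives in $\log y$ are $O(y)$ for $J_{k_j-1}$ and $O(y^{-\varepsilon})$ for $B_\nu$. Integration by parts leaves two cases, up to negligible errors.

* If $x_j\le q^\varepsilon$, then $n_j\preccurlyeq Z_j$. After a dyadic partition, $W_j(n)=U_j(n/n_j^0)$, where $n_j^0\preccurlyeq Z_j$ and $U_j$ is tame and supported in $1/2\le|v|\le2$. Only $O(\ell)$ ranges occur, since $Nn\gg1/E$.
* If $x_j>q^\varepsilon$, only the phases $\pm2x_j\sqrt t(1-\sqrt n)$ matter. Then $W_j$ is supported in $[1/2,2]$ and $W_j(n)=U_j(Y_j(1-n))$, with $U_j$ tame.

In particular $\widetilde W(\chi)\preccurlyeq1/Y$, and $\widetilde W(\chi)$ is negligible unless $t_j\preccurlyeq Y_j$ for all $j$.

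There are $\preccurlyeq EZ$ values of $n$, none equal to $1$. Also $\tau^C\ll\tau$ on non-zero ideals. So $\mathcal D\preccurlyeq E$, and we may assume $E\ge q^{-\eta}$. Then $M_2\gg q^{1-\eta-T}\ge q^{0.44}$.

### 4.4. Small and medium moduli

By Lemma 1, any sequence $a\preccurlyeq1$ supported on norms $\ll M$ satisfies
$$N(\mathfrak g,\mathfrak e)^2\int_{\mathcal X(2C/N\mathfrak e,\mathbf Y)}|a(\chi;\mathfrak e,\mathfrak g)|^2d\chi\preccurlyeq M^2\Big(\frac{C^2Y}M+\frac{N(\mathfrak g,\mathfrak e)^2}{N\mathfrak g^2}\Big).\tag{4.6}$$
For each $\mathfrak e$ there are $\preccurlyeq1$ relevant ideals dividing $\mathfrak e^\infty$.

**• The case $CY\le q^{\delta+\eta}$.** We bound $\mathcal K$ and $\mathcal P$ separately. Put
$$\mathcal B=\sum_{N\mathfrak e\le2C}\ \sum_{\mathfrak g_1\mathfrak g_2\mid\mathfrak e^\infty}\frac{N(\mathfrak g_1,\mathfrak e)N(\mathfrak g_2,\mathfrak e)}{N\mathfrak e}\int_{\mathcal X(2C/N\mathfrak e,\mathbf Y)}|a_1(\chi;\mathfrak e,\mathfrak g_1)a_2(\chi;\mathfrak e,\mathfrak g_2)|\,d\chi.$$
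Apply Cauchy's inequality and use (4.6) for $a_2$. For $a_1$, use (C) if $N\mathfrak g_1\le q^\eta N\mathfrak e$, and (4.6) otherwise. This bounds $\mathcal B/L$ by a negative power of $q$.

By the second derivative test, the Mellin transform of $J\phi_{\mathbf x}$ is $\preccurlyeq Z^{-1/2}Y^{-1}$. It is negligible unless $t_j\preccurlyeq Y_j$. Apply Lemma 2 to $\mathcal K$ and sum trivially over $\mathfrak m$, using $\sum_{\mathfrak m}N(\mathfrak m,\mathfrak e)\preccurlyeq M_0$. This gives
$$\mathcal K\preccurlyeq\frac{M_0^{1/2}}{(qLZ)^{1/2}CY}\,\mathcal B=\frac{\mathcal B}{LZ}.$$

In $\mathcal P$, the factor $r_{\mathfrak c}(\mathfrak l)$ depends only on $\mathfrak g=(\mathfrak l,\mathfrak c^\infty)$ and is at most $N(\mathfrak g,\mathfrak c)$ in modulus. Insert a redundant smooth function of $N\mathfrak l/L$ and apply Mellin inversion. The terms of $\mathcal B$ with $\mathfrak e=\mathfrak c$ and $\chi=N^{it}$ then give $\mathcal P\preccurlyeq\mathcal B/L$.

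**• The case $CY>q^{\delta+\eta}$ and $M_0\le q^{1-\eta}/E$.** Apply Lemma 2 to (4.5), where $\mathfrak n=n\mathfrak{lq}^{-1}$ has norm $\preccurlyeq EZ$. Conjugate the sum over $\mathfrak n$ and combine it with $a_2$ into one Dirichlet polynomial. Then use Cauchy's inequality and Lemma 1. The divisors of $\mathfrak e^\infty$ cost nothing, because $N(\mathfrak g,\mathfrak e)\le N\mathfrak g$ and $N(\mathfrak g,\mathfrak e)^2\le N\mathfrak g\,N\mathfrak e$. We find
$$\mathcal D\preccurlyeq\frac E{CY}\Big(1+\frac{C^2Y}{M_1}\Big)^{1/2}\Big(1+\frac{C^2Y}{M_2EZ}\Big)^{1/2}\ll\frac E{CY}+\frac{E+E^{1/2}}{M_2^{1/2}}+\Big(\frac{EM_0}q\Big)^{1/2}\ll q^{-\eta/2}.$$

### 4.5. Large moduli

It remains to treat $M_0>q^{1-\eta}/E$. By (F) we may replace $b$ by $b'*b''$, absorbing $\mathfrak l_0$ in $b''$. Thus $\mathfrak l=\mathfrak{ab}$ with $\mathfrak b\sim P$, and $q/M_0\ll P$.

**• Dispersion.** Fix $\mathfrak a_0$ and write $\mathfrak a=a\mathfrak a_0^{-1}$, with $a_j\asymp A=(L/P)^{1/d}$. Put $v=na\in\mathfrak{qa}_0\mathfrak b^{-1}$. Then $v_j\preccurlyeq AZ_j$, and $(1-n)\mathfrak l=(a-v)\mathfrak{ba}_0^{-1}$. There are $\preccurlyeq EZ/P$ non-zero values of $v$ in $\mathfrak a_0$. They contribute $\preccurlyeq E/P$ to $\mathcal D$, and we discard them.

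Set $X_j=AZ_j/Y_j$, so that $NX=LZ/(PY)$. Remove the $a_j$ from the denominators in $W(v/a)$ by Mellin inversion. At the places with $x_j>q^\varepsilon$, this leaves a tame function of $(a_j-v_j)/X_j$. At the other places it leaves a function of $v_j$, and we insert a redundant tame function of $(a_j-v_j)/X_j$. Cauchy's inequality gives
$$|\mathcal D|^2\preccurlyeq\frac{\mathcal V}{LPZ^2},\qquad\mathcal V=\sum_{a\in\mathfrak a_0}\Big|\sum_{\mathfrak b,v}c(\mathfrak b,v)\varphi_{\mathfrak b}(a-v)\Big|^2.\tag{4.7}$$
Here $c(\mathfrak b,v)\preccurlyeq1$ is supported on the pairs just described. With $U$ tame,
$$\varphi_{\mathfrak b}(m)=\tau^C(m\mathfrak{ba}_0^{-1})U(m/X)\quad\text{for }m\in\mathfrak a_0\mathfrak b^{-1},$$
and $\varphi_{\mathfrak b}(m)=0$ for other $m\in F$.

Open the square, and put $\mathfrak g=(\mathfrak b_1,\mathfrak b_2)$ and $h=v_2-v_1$. Note that $\sum_{\mathfrak b_1,\mathfrak b_2}N\mathfrak g\preccurlyeq P^2$.

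If $h=0$, then $v_1\in\mathfrak{qa}_0\mathfrak g^{-1}$, which allows $\preccurlyeq EZN\mathfrak g/P$ values. Since $a\ne v_1$, these terms contribute $\preccurlyeq PEZ(1+NX)\ll LEZ^2$.

Now let $h\ne0$ and $m=a-v_1$. If $\varphi_{\mathfrak b_1}(m)\varphi_{\mathfrak b_2}(m-h)\ne0$, then $m+v_1\in\mathfrak a_0\mathfrak g^{-1}$. We detect the condition $m+v_1\in\mathfrak a_0$ by averaging $e(r(m+v_1))$ over $r\in(\mathfrak a_0\mathfrak d)^{-1}/\mathfrak g(\mathfrak a_0\mathfrak d)^{-1}$.

There are $\preccurlyeq(EZ)^2$ pairs $(v_1,v_2)$, and each $h$ arises from $\preccurlyeq1+EZN\mathfrak g/P$ of them. Moreover $v_{\mathfrak q}(h)=1$ in every non-zero term, because $P^2NX\ll q^{1+\rho+3\delta}<q^{1.6}$. So the pair $(\mathfrak b_1,\mathfrak b_2)$ contributes
$$\preccurlyeq EZ\Big(1+\frac{EZN\mathfrak g}P\Big)^{1/2}\max_r\Big(\sum_{v_{\mathfrak q}(h)=1}|S(h)|^2\Big)^{1/2},\tag{4.8}$$
where $S(h)=\sum_me(rm)\varphi_{\mathfrak b_1}(m)\overline{\varphi_{\mathfrak b_2}(m-h)}$.

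**• The shifted convolution.** Put $H=P\,NX/C^2=qY/M_0$. Then $1\preccurlyeq H\ll PY$.

**Lemma 5.**
$$\sum_{v_{\mathfrak q}(h)=1}|S(h)|^2\preccurlyeq q^{2\theta}P^2\,N\mathfrak g\,NX\Big(1+\frac{NX}q\Big)\Big(1+\frac HP\Big).$$

*Proof.* For $g$ with bottom row $(c,d)$, let $\operatorname{ht}(g)=|\det g|/\|(c,d)\|^2$ be its adelic height, and write $\cot\vartheta_j=d_j/c_j$. Let $y$ be an idele with $y_\infty=1/X$ and associated ideal $(\mathfrak a_0\mathfrak d)^{-1}$. Let $b_i$ be a finite idele for $\mathfrak b_i$, and put $H_i=(|yb_i|C^2)^{-1}\asymp H$. With $\check U$ the inverse Fourier transform of $U$, define
$$\xi_i(g)=H_i^{1/2}\,w\Big(\sqrt{H_i/\operatorname{ht}(g)}\prod_j|\sin\vartheta_j|\Big)\check U(\cot\vartheta_1,\dots,\cot\vartheta_d),\qquad\mathcal E_i(g)=\sum_{\gamma\in\mathbf B(F)\backslash\mathbf G(F)}\xi_i(\gamma g).$$

The function $\xi_i$ vanishes on $\mathbf B(\mathbb A)$. At $\begin{pmatrix}0&-1\\yb_i&yb_ix\end{pmatrix}$ it equals $H_i^{1/2}w(N\mathfrak c/C)\check U(x_\infty)$, where $\mathfrak c$ is the denominator of $x_f$. Unfolding therefore gives
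$$\mathcal E_i(\mathbf n(x)\mathbf a(yb_i))=D^{-1/2}|yb_i|^{1/2}\sum_m\varphi_{\mathfrak b_i}(m)\psi(mx).$$
Put $r'=-r/y_f\in\widehat{\mathcal O}_F$, $g_1=\mathbf n(r')\mathbf a(b_1)$, $g_2=\mathbf a(b_2)$ and $\Phi(g)=\mathcal E_1(gg_1)\overline{\mathcal E_2(gg_2)}$. Then
$$|S(h)|\asymp P\,NX\,|\widehat\Phi_y(h)|.\tag{4.9}$$

The function $\Phi$ is invariant under $K'=g_1K_fg_1^{-1}\cap g_2K_fg_2^{-1}$. In the Bruhat–Tits trees, $g_1$ and $g_2$ represent the balls $r'+\mathfrak b_1$ and $\mathfrak b_2$. The geodesic between them passes through the ball $\mathfrak e=(r',\mathfrak g)$, and its length is given by the ideal $\mathfrak n=\mathfrak b_1\mathfrak b_2\mathfrak e^{-2}$. The group $K'$ fixes this geodesic. Hence $(\operatorname{vol}K')^{-1}\preccurlyeq N\mathfrak n$, and we may take $\kappa=N\mathfrak e$. Also $\mathbf n(x)\in K'$ exactly when $x\in\mathfrak b_1\cap\mathfrak b_2$. Thus $\iota\preccurlyeq N\mathfrak g/N\mathfrak e^2$.

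It remains to bound $\mathcal S(\Phi)$. On the support of $\xi_i$ we have $\operatorname{ht}\asymp H\prod\sin^2\vartheta_j$. By the decay of $\check U$, the function $\xi_i$ and all its right derivatives are $\preccurlyeq H^{1/2}(\operatorname{ht}/H)^21_{\operatorname{ht}\ll H}$. Put
$$\Theta(g)=H\sum_{\substack{\gamma\in\mathbf B(F)\backslash\mathbf G(F)\\\operatorname{ht}(\gamma g)\ll H}}\big(\operatorname{ht}(\gamma g)/H\big)^2.$$
By Lemma 3(i), there are $O(1+1/H')$ cosets of height $\asymp H'$. So $\Theta\ll1+H\preccurlyeq H$, and the square of each derivative of $\mathcal E_i$ is $\preccurlyeq\Theta$.

Unfolding shows that $\int\Theta\ll1$, so that $\|\Theta\|_2^2\preccurlyeq H$. It also shows that $\Theta$ is orthogonal to cusp forms. The continuous spectrum is tempered, and therefore
$$\mathcal S(\Phi)^2\preccurlyeq\langle R(g_1)\Theta,R(g_2)\Theta\rangle\preccurlyeq1+HN\mathfrak n^{-1/2}\ll1+HN\mathfrak e/P.$$
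Lemma 3(iii) now gives
$$\sum_{v_{\mathfrak q}(h)=1}|\widehat\Phi_y(h)|^2\preccurlyeq q^{2\theta-1}\frac{N\mathfrak g}{N\mathfrak e^2}\Big(\frac q{NX}+N\mathfrak e\Big)\Big(1+\frac{HN\mathfrak e}P\Big).$$
Together with (4.9), this proves the lemma. ∎

We have $NX(1+H/P)\ll LZ/P$ and $NX/q\le EZ/P$. Summing (4.8) over $\mathfrak b_1,\mathfrak b_2$ yields
$$\mathcal V\preccurlyeq LEZ^2+q^\theta P^3EZ(1+EZ/P)(LZ/P)^{1/2}.$$
By (4.7),
$$|\mathcal D|^2\preccurlyeq\frac EP+q^{\theta-1/2}\big(P^{3/2}E^{1/2}+P^{1/2}E^{3/2}Z^{1/2}\big).$$
The first term is $\ll q^{-\eta}$. The others are bounded by negative powers of $q$, because $3\rho+\delta$ and $\rho+5\delta$ are both less than $7\rho/2=1-2\theta$. This proves Proposition 2. ∎

## 5. The mollified moments

### 5.1. Proof of Proposition 1

On profiles, define commuting operators $A_i$, with adjoints $A_i^*$, by
$$A_if(\mathfrak r)=\sum_{\mathfrak p}\frac{u(\mathfrak p)^i}{N\mathfrak p}f(\mathfrak{rp}),\qquad A_i^*f(\mathfrak r)=\sum_{\mathfrak p\mid\mathfrak r}u(\mathfrak p)^if(\mathfrak r/\mathfrak p).$$
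Write $A=A_1$. Cauchy's inequality and Mertens' theorem show that $\|A_i\|\le T+o(1)$. Set
$$\mathcal Q_0(f)=\|f\|^2+4\langle f,Af\rangle,\qquad\mathcal Q_1(f)=\frac23\sum_{a+b+c=3}\frac{3!\,2^{-c}}{a!\,b!\,c!}\langle A^af,A^bf\rangle-\frac23\langle f,A_3f\rangle.\tag{5.1}$$

By the Hecke relations, the square of the sum over $\mathfrak m$ in $\mathrm M$ is
$$\sum_{\mathfrak e}\frac1{N\mathfrak e}\sum_{\mathfrak m_1,\mathfrak m_2}x_{\mathfrak{em}_1}x_{\mathfrak{em}_2}\frac{\lambda(\mathfrak m_1\mathfrak m_2)}{N(\mathfrak m_1\mathfrak m_2)^{1/2}}.$$
Each sequence $\mathfrak m\mapsto x_{\mathfrak{em}}$ is a superposition of blocks. By §3 and Proposition 2, only the main terms of (3.1) and (4.1) matter.

These main terms factor over primes. For $\mathfrak l_0$ supported on $\Sigma$, their factors at $\Sigma$ are the Sato–Tate means of $\lambda(\mathfrak l_0)L_\Sigma(\frac12+\alpha)$ and of $\lambda(\mathfrak l_0)L_\Sigma(\frac12\pm\alpha)L_\Sigma(\frac12\pm\beta)$; the second includes the Euler factors of $\zeta_F$. After multiplication by $\mathsf W$ and by the inverse Euler factors in $\mathrm M$, the primes of $\Sigma$ thus contribute $1+O(1/\ell)$.

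Write $\alpha=s_1/\ell$ and $\beta=s_2/\ell$. For the first moment,
$$\sum_{\mathfrak m}\frac{x_{\mathfrak m}}{N\mathfrak m^{1+\alpha}}=\sum_{\mathfrak r}\frac{f(\mathfrak r)}{N\mathfrak r}\prod_{\mathfrak p\mid\mathfrak r}\big(2-e^{-s_1u(\mathfrak p)}\big),\qquad Q^\alpha\gamma(\alpha)=e^{s_1/2}+O(1/\ell).$$
Cauchy's formula in $s_1$ gives the first assertion.

For the second moment, put $\mathsf t(\mathfrak l)=\sum_{\mathfrak{ab}=\mathfrak l}N\mathfrak a^{-\alpha}N\mathfrak b^{-\beta}$. Then
$$\mathsf t(\mathfrak m_1\mathfrak m_2)=\sum_{\mathfrak f\mid(\mathfrak m_1,\mathfrak m_2)}\mu(\mathfrak f)N\mathfrak f^{-\alpha-\beta}\,\mathsf t(\mathfrak m_1/\mathfrak f)\,\mathsf t(\mathfrak m_2/\mathfrak f).$$
This diagonalises the sum over $\mathfrak e,\mathfrak m_1,\mathfrak m_2$, which becomes
$$\sum_{\mathfrak r}\frac1{N\mathfrak r}\prod_{\mathfrak p\mid\mathfrak r}\big(1-N\mathfrak p^{-1-\alpha-\beta}\big)\Big(\sum_{\mathfrak m}\frac{f(\mathfrak{rm})}{N\mathfrak m}\prod_{\mathfrak p\mid\mathfrak m}\big(2-e^{-s_1u(\mathfrak p)}-e^{-s_2u(\mathfrak p)}\big)\Big)^2.$$
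The inner sum is $O(1)$, uniformly in $z$. It equals $e^{\mathsf A}f(\mathfrak r)$, where $\mathsf A=\sum_{i\ge1}(-1)^{i-1}(s_1^i+s_2^i)A_i/i!$. Replacing the product over $\mathfrak p\mid\mathfrak r$ by $1$ costs $O(c_\Sigma\ell/z)$. So the shifted second moment is
$$(c_\Sigma\ell)^2\Big(\frac{\mathcal G(s_1,s_2)-\mathcal G(-s_1,-s_2)}{s_1+s_2}+o(1)\Big),\qquad\mathcal G(s_1,s_2)=e^{(s_1+s_2)/2}\langle e^{\mathsf A}f,e^{\mathsf A}f\rangle.$$
The quotient is entire. Its constant term is $\mathcal Q_0(f)$ and its coefficient of $s_1s_2$ is $\mathcal Q_1(f)$. Cauchy's formula completes the proof. ∎

### 5.2. Optimisation

Put $T_1=T+\frac12$, $\varkappa_0=2T_1$ and $\varkappa_1=\frac23T_1^3$. Let $f_j$ be the profile $(u+\frac12)^j$ on $u\le T$.

**Lemma 6.** *For every profile $\Delta$, the bilinear form attached to $\mathcal Q_j$ satisfies $\mathcal Q_j(f_j,\Delta)=\varkappa_j\langle f_j,\Delta\rangle+o(1)$.*

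*Proof.* By Mertens' theorem, $A$ acts on polynomials in $u$ as integration from $u$ to $T$, with a uniform error $o(1)$. For $j=0$ the claim is then the identity $1+2(T-u)+2u=2T_1$.

For $j=1$, put $w=u+\frac12$ and $F_i=(\frac12+A)^if_1$. Up to $o(1)$,
$$Af_1=\tfrac12(T_1^2-w^2),\qquad A^2f_1=\tfrac13T_1^3-\tfrac12T_1^2w+\tfrac16w^3,\qquad A_3f_1=2A^3f_1.$$
We must show that
$$F_3-A^3f_1+3A^*F_2+3A^{*2}F_1+A^{*3}F_0-\tfrac12A_3^*F_0=T_1^3w.\tag{5.2}$$
With $u_i=\sum_{\mathfrak p\mid\mathfrak r}u(\mathfrak p)^i$, Taylor's formula gives
$$\begin{aligned}A^*F_2&=uF_2-u_2F_2'+\tfrac12u_3F_2''-\tfrac16u_4,\\A^{*2}F_1&=(u^2-u_2)F_1+2u^2u_2-3uu_3-u_2^2+2u_4,\\A^{*3}F_0&=(u^3-3uu_2+2u_3)w-3(u^2u_2-u_2^2-2uu_3+2u_4),\\A_3^*F_0&=u_3w-u_4.\end{aligned}$$
Since $F_2'+F_1=-u/2$ and $F_2''=u-\frac12$, all terms in (5.2) containing $u_2,u_3,u_4$ cancel. What remains is $F_3-A^3f_1+3uF_2+3u^2F_1+u^3w$, which equals $T_1^3w$. ∎

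Let $f=f_j-\Delta$ be admissible and let $\mathsf W\ge0$. Use the inequality $1_{X\ne0}\ge2X-X^2$, with $X=\mathcal L^{(j)}(0)\mathrm M/(\varkappa_jc_\Sigma\ell^{j+1})$. Proposition 1 and Lemma 6 give
$$\sum\nolimits^h\mathsf W\,1_{\mathcal L^{(j)}(0)\ne0}\ge\frac12\Big(1-\frac1{(1+2T)^{2j+1}}\Big)-\frac{\mathcal Q_j(\Delta)}{\varkappa_j^2}+o(1).\tag{5.3}$$

## 6. Two admissible profiles

Put $T_0=\frac12-\eta$. We replace the sharp cutoff $u\le T$ by a fixed smooth function of $N\mathfrak r/q^T$. This changes a profile by $o(1)$ in norm, so it does not affect (5.3). In a block, this cutoff and $f_j$ are absorbed in the tame weight.

To verify (F), we separate tame functions of the norm by Mellin inversion. A condition $\varphi(\mathfrak b)<\varphi'(\mathfrak a)$, where $\varphi$ takes $q^{O(1)}$ values, can also be separated, at a cost $O(\ell)$. To do so, replace the values by their ranks and expand the indicator function of an interval in a Fourier series. The same holds for equalities.

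### 6.1. An arbitrary field

Let $\mathscr P$ be the set of primes with $\frac1{10}<u(\mathfrak p)\le\frac15$. Let $\mathcal F(R)$ be the finite set of characters with conductor of norm at most $R$, all $|t_j|\le R$, and $\sum t_j=0$. Put $R_0=q^{2\delta}$. Divide $(q^{1/10},q^{1/5}]$ into intervals $I$ of relative length $\asymp R_0^{-2}$.

**Lemma 7.** *If $\delta$ is small enough in terms of $F$, there are real numbers $b_{\mathfrak p}$, for $\mathfrak p\in\mathscr P$, such that $|b_{\mathfrak p}-1|\le1/100$ and*
$$\sum_{N\mathfrak p\in I}b_{\mathfrak p}\chi(\mathfrak p)\log N\mathfrak p=0$$
*for every $I$ and every $\chi\in\mathcal F(R_0)\setminus\{1\}$.*

*Proof.* Let $\langle\chi\rangle$ be the mean of $\chi(\mathfrak p)$ over $N\mathfrak p\in I$, with weights $\log N\mathfrak p$. We follow Gallagher [G], using two facts about the zeros of height at most $R$ of the $L(s,\chi)$ with $\chi\in\mathcal F(R)$.

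* By [TZ], the total number with real part greater than $\sigma$ is $\ll R^{A(1-\sigma)}$, where $A$ depends only on $F$.
* None has real part greater than $1-c/\log R$. This is the classical zero-free region [IK, Theorem 5.35]; its possible exception belongs to a real character and is excluded by (Q).

Apply the explicit formula, truncated at a sufficiently large fixed power of $R_0$. For $x\in I$ and small $\delta$, the two facts bound the sum of $x^{\Re s-1}$ over all these zeros $s$ by $O(e^{-c'/\delta})$. The truncation and the prime powers contribute $o(1)$. Hence
$$\sum_{1\ne\chi\in\mathcal F(R_0^2)}|\langle\chi\rangle|\le\frac1{200}.$$

The matrix $(\langle\chi\overline{\chi'}\rangle)_{\chi,\chi'\in\mathcal F(R_0)}$ is therefore within $1/200$ of the identity as an operator on $\ell^1$. Let $(c_{\chi'})$ be the preimage of the basis vector at $\chi=1$. Then $b_{\mathfrak p}=\Re\sum c_{\chi'}\overline{\chi'(\mathfrak p)}$ has the required properties, since $\mathcal F(R_0)$ is closed under conjugation. ∎

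Define
$$f(\mathfrak r)=\begin{cases}f_j(\mathfrak r),&u(\mathfrak r)\le T_0,\\[2pt]\frac12f_j(\mathfrak r)\sum_{\mathfrak p\mid\mathfrak r,\ \mathfrak p\in\mathscr P}b_{\mathfrak p},&u(\mathfrak r)>T_0.\end{cases}\tag{6.1}$$

**Lemma 8.** *If $\delta$ is small enough in terms of $F$, the profile (6.1) is admissible.*

*Proof.* Since $M_1\ge q^{(1-\eta)/2}$, the block $a_1$ lies in the range $u>T_0$, and its parameter $\mathfrak r$ has no prime factor in $\mathscr P$. Up to a tame weight, $a_1(\mathfrak m)$ is therefore
$$\sum_{\mathfrak{pm}'=\mathfrak m,\ \mathfrak p\in\mathscr P}b_{\mathfrak p}\,\mu(\mathfrak m'),$$
with $\mathfrak m'$ prime to $\mathfrak p$, $\mathfrak r$ and $\Sigma$. The condition $\mathfrak p\nmid\mathfrak m'$ excludes at most five equalities. So (F) holds with $\mathfrak b=\mathfrak p$.

In (C), the set of characters has measure $\preccurlyeq q^{2\delta+2\eta}$, by Lemma 1. It thus suffices to save a factor $q^{2\delta}$ for each character. The ideal $\mathfrak e$ has no prime factor in $\mathscr P$. We may drop the condition $\mathfrak p\nmid\mathfrak m'$, at relative cost $\preccurlyeq q^{-1/10}$.

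Write $\chi=\chi_0N^{it}$, with $\chi_0\in\mathcal F(R_0)$ and $|t|\le R_0$. If $\chi_0\ne1$, sum over $\mathfrak p$ first. The remaining weight varies by $\preccurlyeq R_0^{-1}$ on each $I$, so Lemma 7 gives the saving.

If $\chi_0=1$, sum over $\mathfrak m'$ first. This sum has length at least $q^{1/4}$. By (Q) we have $1/\zeta_F(s)\ll(2+|s|)^\varepsilon$ in $\Re s\ge31/32+\varepsilon$. Shifting the contour saves $q^{1/128-\varepsilon}$. ∎

### 6.2. A field satisfying (Z)

Take $\delta$ close to $\rho/2$. Let $\mathscr E_0$ consist of the ideals $\mathfrak r_0$ with $T_0<u(\mathfrak r_0)\le T$ that are either prime or a product $\mathfrak p_1\mathfrak p_2$ of distinct primes with
$$e^{-1}\le u(\mathfrak p_1)/u(\mathfrak p_2)\le e\qquad(e=2.718\ldots).$$
Let $\mathscr E$ be the set of multiples of such ideals in the support of $f_j$, and put
$$f=f_j\,(1-1_{\mathscr E}).\tag{6.2}$$
Removing $\mathscr E$ eliminates the ideals that have no suitable factor. The constant $e$ is chosen so that $\mu$ has mean zero on $\mathscr E_0$.

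Call a prime *small* if $u(\mathfrak p)\le\delta+2\eta$. Every prime factor of an element of $\mathscr E_0$ has $u>0.134$, so is not small. It follows that an ideal lies in $\mathscr E$ exactly when its part free of small primes lies in $\mathscr E_0$.

**Lemma 9.** *Under (Z), the profile (6.2) is admissible.*

*Proof.* The parameters $\mathfrak r$ of both blocks have norm $\ll q^{\delta+\eta}$, so all their prime factors are small. The same holds for $\mathfrak e$ and $\mathfrak g$ in (C).

**• Condition (F).** Write $\mathfrak m_i=\mathfrak s_i\mathfrak m_i'$, where $\mathfrak s_i$ is the product of the small primes. If $\mathfrak m_1'\mathfrak m_2'$ has a prime factor with $u\le\rho$, take the least one as $\mathfrak b$.

Otherwise each $\mathfrak m_i'$ has at most two prime factors, since $3\rho>T$. As $T-\rho<e\rho$, a non-zero coefficient forces $u(\mathfrak m_i')\le T_0$. Hence $N(\mathfrak s_1\mathfrak s_2)\gg Lq^{2\eta-1}$. List the primes of $\mathfrak s_1$ in a fixed order, followed by those of $\mathfrak s_2$. Let $\mathfrak b$ be the shortest initial product of norm at least $Lq^{\eta-1}$. Then $N\mathfrak b\ll q^{2\delta+3\eta}\le q^\rho$.

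In both cases, $\mathfrak b$ is linked to its cofactor only by tame weights and boundedly many inequalities. This proves (F).

**• Condition (C).** By Minkowski's inequality, it suffices to save a power of $q$ over $M^2$ in the mean square of $\sum\mu(\mathfrak m)\chi(\mathfrak m)w(N\mathfrak m/M)$, in two situations:

(a) $\mathfrak m$ runs over all ideals prime to $\mathfrak{re}$ and $\Sigma$, and $M=M_1/N\mathfrak g$;

(b) $\mathfrak m$ runs over $\mathscr E_0$, and $M=M_1/N(\mathfrak{gs})\gg q^{T_0}$ for a fixed small part $\mathfrak s$.

Since $4\delta<1/2$, in both situations $M\ge q^{1/4}$ and $M\ge q^\eta(R^2Y)^2$.

By (Z) and Perron's formula there is $\sigma_1<1$ with the following property. For $\chi$ of analytic conductor $q^{O(1)}$, the sums of $\mu\chi$ and $\Lambda\chi$ up to norm $x\le q$ are $\preccurlyeq x^{\sigma_1}$, also under our coprimality conditions. The only exception is the term $x^{1+it}/(1+it)$, which occurs for $\Lambda$ when $\chi=N^{it}$.

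Fix $\eta_2$ much smaller than $\eta(1-\sigma_1)/d$. Call $\chi$ *major* if $\chi=N^{it}$ with $|t|\le q^{2\eta_2}$.

For major characters, (a) is immediate. For (b), the number of primes of norm at most $x$ is $\operatorname{li}(x)$, up to a power saving. The same is true of the products $\mathfrak p_1\mathfrak p_2$ satisfying the ratio condition, because their density at $x$ is
$$\frac1{2\log x}\int_{1/(1+e)}^{e/(1+e)}\frac{ds}{s(1-s)}=\frac1{\log x}.$$
The two classes carry opposite signs of $\mu$, so partial summation gives a power saving.

For the other characters, first smooth the inequalities defining $\mathscr E_0$ over a relative length $q^{-\eta_2}$. By Lemma 1, the error has mean square $\preccurlyeq q^{-\eta_2}M^2$. Separating variables now introduces only twists $N^{it}$ with $t\preccurlyeq q^{\eta_2}$.

Consider a bilinear sum in which one variable has coefficient $\mu$ or $\Lambda$ and norm at least $q^\eta$, while the other has norm $\gg R^2Y$. Bound the first pointwise and apply Lemma 1 to the second. The mean square is then $\preccurlyeq q^{-2\eta_2}M^2$. This handles the products $\mathfrak p_1\mathfrak p_2$.

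For (a) and for single primes, use Vaughan's identities with $U=q^\eta$. On ideals of norm greater than $U$ they read
$$\mu=\mu_{>U}*\mu_{>U}*1-\mu_{\le U}*\mu_{\le U}*1,$$
$$\Lambda=\Lambda_{>U}*\mu_{>U}*1+\mu_{\le U}*\log-\mu_{\le U}*\Lambda_{\le U}*1.$$
The first term of each identity is bilinear of the kind just treated: isolate the smaller of its first two variables. In the remaining terms, move the contour for the smooth variable to $\Re s=0$. Any residue is negligible, and the convexity bound gives $\preccurlyeq U^2(RYq^{d\eta_2})^{1/2}$. This suffices, since the set of characters has measure $\preccurlyeq R^2Y$. ∎

## 7. Conclusion

We evaluate the right-hand side of (5.3). Put $\varsigma=T-T_0$. In both constructions $\Delta$ is supported on $T_0<u\le T$. Cauchy's inequality and Mertens' theorem give, up to $o(1)$,
$$\|A\Delta\|^2\le\varsigma T\|\Delta\|^2.\tag{7.1}$$
The same bound holds for $A_3$.

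### 7.1. The bounds of Theorem 1

Take the profile (6.1), with $\eta\le\delta/10$, so that $\varsigma\le3\delta/5$. On the range $T_0<u\le T$, the number $X$ of prime factors in $\mathscr P$ has mean $\log2+o(1)$, and $X(X-1)$ has mean $\log^22+o(1)$. So $(1-X/2)^2$ has mean less than $0.601$. Since $|b_{\mathfrak p}-1|\le1/100$, for small $\delta$ we get
$$\|\Delta\|^2\le\tfrac23\varsigma\le\tfrac25\delta.$$

Put $\mathsf s_0=1/4$ and $\mathsf s_1=3/16$. By (7.1), $\mathcal Q_j(\Delta)/\varkappa_j^2=(\mathsf s_j+O(\sqrt\delta))\|\Delta\|^2$. The first term on the right of (5.3) exceeds its value at $T=1/2$ by $\mathsf s_j\delta/2+O(\delta^2)$. Hence the right-hand side of (5.3) exceeds $1/4$, respectively $7/16$, by at least
$$\mathsf s_j\delta\big(\tfrac1{10}-O(\sqrt\delta)\big)+o(1).$$
This is positive for a small $\delta$ depending only on $F$.

### 7.2. The bounds of Theorem 2

Take the profile (6.2), and let $\delta\to25/224$ and $\eta\to0$. Then $T\to249/448$ and $\varsigma\to25/448$. We compute with these limits and omit the terms $o(1)$. By the density found in Lemma 9,
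$$\|1_{\mathscr E}\|^2=\int_{1/2}^T\frac2v(T-v)\,dv=2T\log(2T)-2T+1<0.00601.$$
Hence $\|\Delta\|^2\le0.00601\,T_1^{2j}$.

For any profile $f'$, the inequality $2|f'(\mathfrak r)f'(\mathfrak{rp})|\le f'(\mathfrak r)^2+f'(\mathfrak{rp})^2$ gives $|\langle f',Af'\rangle|\le\frac T2\|f'\|^2$. On $\mathscr E$, the operator $A$ changes only the small part of the ideal, and that part has $u\le\varsigma$. The same arguments therefore give
$$\langle\Delta,A\Delta\rangle\le\tfrac\varsigma2\|\Delta\|^2,\qquad\langle\Delta,A^i\Delta\rangle\le\varsigma^i\|\Delta\|^2,\qquad\langle A\Delta,A^2\Delta\rangle\le\tfrac12\varsigma T^2\|\Delta\|^2.$$
Since $\Delta\ge0$, the term $-\frac23\langle\Delta,A_3\Delta\rangle$ may be dropped. With (7.1), we obtain
$$\mathcal Q_0(\Delta)\le(1+2\varsigma)\|\Delta\|^2,$$
$$\tfrac32\mathcal Q_1(\Delta)\le\big(\tfrac18+\tfrac34\varsigma+3\varsigma^2+3\varsigma T+2\varsigma^3+3\varsigma T^2\big)\|\Delta\|^2\le0.3214\,\|\Delta\|^2.$$
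The right-hand side of (5.3) is therefore at least
$$0.263213-0.001499>0.2617\quad(j=0),\qquad0.446895-0.002332>\tfrac49\quad(j=1).$$

## 8. From the harmonic average to the natural average

By [T, §11.1], the harmonic weight of $\pi$ is inversely proportional to $L(1,\operatorname{sym}^2\pi)$. By [T, §§11.2 and 12.3], for any small fixed $a>0$, this value differs from
$$\sum_{\mathfrak e,\mathfrak f}\frac{\lambda(\mathfrak f^2)}{N(\mathfrak e^2\mathfrak f)}\exp\big(-N(\mathfrak e^2\mathfrak f)/q^a\big)$$
by a quantity whose modulus tends to $0$ in harmonic mean.

By (2.3), the functions $\lambda(\mathfrak f^2)$ in this short sum are orthonormal up to a power saving. So, as $q\to\infty$, the mean square distance from this sum to the finite Euler product $L_\Sigma(1,\operatorname{sym}^2\pi)$ is $O(1/z)$. The Sato–Tate mean of that product is $\zeta_F(2)+O(1/z)$.

Approximate the product uniformly on $[-2,2]^\Sigma$ by a positive polynomial. This yields $\mathsf W\ge0$, of Sato–Tate mean $1$, with
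$$\sum\nolimits^h\big|L(1,\operatorname{sym}^2\pi)-\zeta_F(2)\mathsf W\big|=o(1).$$
Consequently
$$\frac{|\{\pi\in\Pi_{\mathfrak q}^{\mathbf k}:\ \mathcal L^{(j)}(0)\ne0\}|}{|\Pi_{\mathfrak q}^{\mathbf k}|}=\sum\nolimits^h\mathsf W\,1_{\mathcal L^{(j)}(0)\ne0}+o(1).$$
Theorems 1 and 2 now follow from (5.3) and §7. ∎
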